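\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\ii}{\mathrm i}
\newcommand{\bM}{\mathbf M}\newcommand{\sM}{\mathsf M}\newcommand{\sS}{\mathsf S}
\newcommand{\sX}{\mathsf X}\newcommand{\cL}{\mathcal L}\newcommand{\cG}{\mathcal G}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Dynamical scaling limits of Dyson's Brownian motion from arbitrary initial data, and ergodicity of the Dyson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
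\maketitle

\begin{abstract}
For every $\beta>0$, we prove that $N$-particle Dyson Brownian motions converge as soon as the Stieltjes transforms of their initial data converge. The limit is the pathwise unique strong solution of a single infinite-dimensional stochastic differential equation (ISDE), and it depends continuously on its initial state. The only condition on the initial configuration is $\sum_j(1+x_j^2)^{-1}<\infty$, which is necessary. In the bulk, we identify the SDE gap of Kawamoto and Osada with a conserved quantity. We prove that the Dyson model relaxes to Sine$_\beta$ from every configuration with a positive density and convergent principal-value sums. This is a pointwise form of their ergodicity conjecture, for all $\beta$. At the soft edge, we prove that the Airy$_\beta$ line ensemble is a Markov process and the unique strong solution of the ISDE of Osada and Tanemura.
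\end{abstract}

\section{Introduction}\label{s:1}
Fix $\beta>0$ and put $\gamma=\beta/2$. The Gaussian $\beta$-ensemble with parameter $t>0$ is the law on ordered $N$-tuples with density proportional to
\begin{equation}\label{GbE}
\prod_{j<l}|x_j-x_l|^\beta\prod_j e^{-x_j^2/2t}.
\end{equation}
The case $\beta=2$ is the Gaussian unitary ensemble (GUE). The empirical measure obeys the semicircle law with edges $\pm2\sqrt{\gamma Nt}$ \cite{AGZ}. The local limits are the Sine$_\beta$ point process in the bulk \cite{VV} and the Airy$_\beta$ point process at the edge \cite{RRV}.

The associated dynamics is Dyson's Brownian motion
\begin{equation}\label{DBM}
dX^{N,j}_t=dB^j_t+\gamma\sum_{l\ne j}\frac{dt}{X^{N,j}_t-X^{N,l}_t}+v_N\,dt .
\end{equation}
If $v_N=0$ and all particles start at the origin, its law at time $t$ is \eqref{GbE}. Translations and Brownian scaling preserve the form of \eqref{DBM}. A scaling limit is therefore a limit of \eqref{DBM} itself, with initial data and constants $v_N$ depending on $N$. If $v_N\to v$, the formal limit is the Dyson model of Spohn \cite{Sp},
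\begin{equation}\label{Dyson}
dX^j_t=dB^j_t+\gamma\lim_{r\to\infty}\sum_{l\ne j,\ |X^j_t-X^l_t|<r}\frac{dt}{X^j_t-X^l_t}+v\,dt .
\end{equation}

Kawamoto and Osada \cite{KO} found that the formal limit can be wrong. For GUE seen from a bulk position $\theta$, the finite system has drift $-\theta$, while the limit has $v=0$. They called this an SDE gap. They also noted that the state space of \eqref{Dyson} splits into uncountably many invariant components, and they conjectured that each component is ergodic.

Two general questions lie behind their work. Which equation governs the limits of \eqref{DBM} when the initial data are arbitrary? How does its solution behave as $t\to\infty$? We answer the first question, and we answer the second in the bulk.

We begin with the state space. Let $k(x)=(1+x^2)^{-1}$ and let $\HH$ be the upper half-plane. A \emph{state} is a pair $\xi=(\mathbf x,\zeta)$. Here $\mathbf x=(x_j)_{j\in\Z}$ is a nondecreasing sequence in $[-\infty,\infty]$ with $x_j\to\pm\infty$ as $j\to\pm\infty$, and $\zeta=a+\ii q$ is a complex number such that
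\[
b:=q-\sum_jk(x_j)\ge0 .
\]
The finite coordinates are the particles. They may coincide, and their number may be finite. Infinite coordinates contribute nothing to sums over particles. We attach to $\xi$ the function
\begin{equation}\label{m}
m(z)=a+bz+\sum_j\Big\{\frac1{x_j-z}-x_jk(x_j)\Big\},\qquad\text{so that } m(\ii)=\zeta .
\end{equation}
It determines $\xi$ up to a shift of the labels. Let $\sM$ be the set of these functions, with the topology of locally uniform convergence on $\HH$. They are the functions $-f'/f$ with $f$ in the Laguerre--P\'olya class. Let $\bM$ be the set of states, with the metric
\begin{equation}\label{metric}
d(\xi,\xi')^2=|\zeta-\zeta'|^2+\sum_j|s(x_j)-s(x'_j)|^2,\qquad s(x)=\frac{x}{\sqrt{1+x^2}},\quad s(\pm\infty)=\pm1 .
\end{equation}

Put $m^{\diamond j}(z)=m(z)-(x_j-z)^{-1}$ and $\cL m=\gamma mm'+\frac{1-\gamma}2m''$. Our ISDE for $\xi_t=((X^j_t)_j,\zeta_t)$ is
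\begin{align}
dX^j_t&=dB^j_t-\gamma\,m_t^{\diamond j}(X^j_t)\,dt,\label{I1}\\
dm_t(z)&=\cL m_t(z)\,dt-\sum_j\frac{dB^j_t}{(X^j_t-z)^2}.\label{I2}
\end{align}
A solution is a continuous adapted $\bM$-valued process whose set of finite coordinates does not change, and which satisfies \eqref{I1} for these coordinates and \eqref{I2} at the single point $z=\ii$. Throughout the paper, solutions of particle equations are ordered, and each drift and each $|X^j-X^l|^{-1}$ is required to be locally integrable in time.

\begin{theorem}\label{t:1}
Let $\beta>0$ and $\xi\in\bM$, and put $T_*=1/(\gamma b)\in(0,\infty]$.

(1) The ISDE \eqref{I1}--\eqref{I2} has a strong solution on $[0,T_*)$ starting at $\xi$, and pathwise uniqueness holds. The solution satisfies \eqref{I2} for all $z\in\HH$, and $b_t=b/(1-\gamma bt)$. Thus it is global if $b=0$, and it cannot be continued to $T_*$ if $b>0$.

(2) If $\xi^n\to\xi$ and $T<T_*$, then the solutions driven by the same Brownian motions satisfy $\sup_{t\le T}d(\xi^n_t,\xi_t)\to0$ in probability. In particular, on $\{b=0\}$ the solutions form a Markov process whose semigroup preserves bounded continuous functions.
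\end{theorem}

We regard \eqref{DBM} as a process of states by adding infinite coordinates and setting
\begin{equation}\label{mN}
m^N_t(z)=\sum_j\frac1{X^{N,j}_t-z}-\frac{v_N}\gamma .
\end{equation}
The second result says that static convergence implies dynamical convergence.

\begin{theorem}\label{t:2}
Suppose that $m^N_0\to m_0$ in law in $\sM$, and that $T<T_*(m_0)$ almost surely. Then $m^N$ converges in law in $C([0,T];\sM)$ to the solution of \eqref{I1}--\eqref{I2} starting at $m_0$. If the labeled initial states converge in law, then the convergence holds in $C([0,T];\bM)$, and hence for any finite set of tagged particles.

Moreover, every element of $\sM$ is a limit of functions \eqref{mN}, and every sequence with $m^N_0(\ii)$ bounded has a subsequence converging in $\sM$.
\end{theorem}

We next turn to the bulk. For $\rho>0$, let $\sS_\rho$ be the set of configurations such that
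\begin{equation}\label{Srho}
\lim_{j\to\pm\infty}\frac{x_j}{j}=\frac1\rho\qquad\text{and}\qquad \lim_{r\to\infty}\sum_{1<|x_j|<r}\frac1{x_j}\ \text{ exists in }\R .
\end{equation}
No rate of convergence is assumed. We write $\sX_t=\sum_j\delta_{X^j_t}$.

\begin{theorem}\label{t:3}
Let $\rho>0$ and $v\in\R$. From every point of $\sS_\rho$, the Dyson model \eqref{Dyson} has a strong solution such that, almost surely,
\begin{equation}\label{class}
\sX_t\in\sS_\rho\ \text{ for all }t,\qquad \sup_{t\le T}\sup_{r\ge1}r^{-1}\sX_t([-r,r])<\infty\ \text{ for all }T .
\end{equation}
It is pathwise unique among solutions satisfying \eqref{class}. It is the limit in Theorem~\ref{t:2}, whatever the $v_N$ may be, provided that
\begin{equation}\label{gap}
\lim_{y\to\infty}m_0(\ii y)=-v/\gamma+\ii\pi\rho .
\end{equation}
\end{theorem}

\begin{theorem}\label{t:4}
Let $\beta,\rho>0$ and $v\in\R$. For every initial configuration in $\sS_\rho$, the configuration $\sX_t$ of Theorem~\ref{t:3} converges in law, as $t\to\infty$, to Sine$_\beta$ with density $\rho$. This law is the unique invariant probability measure on $\sS_\rho$.
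\end{theorem}

Finally we consider the soft edge. Let $\lambda^{N,j}$, $-N<j\le0$, solve \eqref{DBM} with $v_N=0$, starting from the origin. Put
\[
A^{N,j}_t=\lambda^{N,j}_{N^{1/3}/\gamma+t}-2N^{2/3}-\gamma N^{1/3}t+\gamma^2t^2/4 .
\]
The limit $(A^j)_{j\le0}$ of these processes is the Airy$_\beta$ line ensemble \cite{La,GXZ,HZ}, up to a linear change of time.

\begin{theorem}\label{t:5}
For every $\beta>0$, the process $(A^j_t)_{j\le0}$ is a stationary Markov process and a strong solution of
\begin{equation}\label{Airy}
dA^j_t=dB^j_t+\gamma\lim_{r\to\infty}\Big\{\sum_{l\ne j,\ |A^l_t|<r}\frac1{A^j_t-A^l_t}-\frac{2\sqrt r}\pi\Big\}dt .
\end{equation}
It is pathwise unique among solutions whose one-time laws are Airy$_\beta$ and for which $\sum_jk(A^j_t)$ is locally bounded in $t$.
\end{theorem}

\begin{itemize}
\item The condition $\sum_jk(x_j)<\infty$ cannot be weakened. The difference of the forces on two distinct particles $x_j,x_l$ contains the series $\sum_n(x_j-x_n)^{-1}(x_l-x_n)^{-1}$, which diverges without it. We do not treat sequences with $m^N_0(\ii)\to\infty$, nor times beyond $T_*$.

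\item The SDE gap is a failure of two limits to commute. By \eqref{mN} and \eqref{gap},
\[
v_N=-\gamma\lim_{y\to\infty}\re m^N_0(\ii y),\qquad v=-\gamma\lim_{y\to\infty}\lim_{N\to\infty}\re m^N_0(\ii y).
\]
The drift $v$ is constant because the value of $m_t$ at $\ii\infty$ is conserved. The equation in \cite{KO} has a further term $-X/N$, which is removed by a deterministic change of space and time that tends to the identity.

\item For $\beta=1,2,4$, equations \eqref{Dyson} and \eqref{Airy} were solved for almost every equilibrium configuration in \cite{O,OT,OT2}; see \cite{KO2} for the corresponding limit theorems. Tsai \cite{Ts} solved \eqref{Dyson} for $\beta\ge1$, assuming a polynomial rate in the first limit of \eqref{Srho} and, for uniqueness, a moment condition on the gaps. Katori and Tanemura \cite{KT} used entire functions to construct the dynamics at $\beta=2$.

The closest work to Theorems~\ref{t:1} and \ref{t:2} is that of Assiotis and Li \cite{AL}. They show that the limiting configuration does not determine the limiting dynamics, and they study extended states through determinantal formulas at $\beta=2$ and comparison of gaps at $\beta\ge1$. The idea of extending the state comes from there and from \cite{AM}. Equation \eqref{I2} for infinitely many poles is due to Huang and Zhang \cite{HZ}. To our knowledge, neither convergence on the whole of $\sM$ for $\beta\ne2$, nor pathwise uniqueness on it for any $\beta$, was known.

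\item Ergodicity of the equilibrium process at $\beta=2$ was proved in \cite{OO,Su}, and tail triviality of Sine$_\beta$ in \cite{AS}. These are statements about almost every configuration. Relaxation from the integer lattice at $\beta=2$ was proved in \cite{KT}. Theorem~\ref{t:4} with $\beta=2$ and $\rho=\sqrt{2-\theta^2}/\pi$ gives the conjecture of \cite{KO} for an explicit component and for each of its points. For finite systems with $\beta\ge1$, local relaxation under quantitative hypotheses on the initial data is proved in \cite{LSY}.

\item Several tools in Section~\ref{s:6} have earlier forms: coupling through a common noise \cite{BEYY}, complex characteristics \cite{HL,Bo}, subordination \cite{Bi}, and the deduction of convergence from uniqueness of solutions defined for all times \cite{HZ}. Convergence to the Airy$_\beta$ line ensemble is known, and so is its universality \cite{HZ,HXX}. What Theorem~\ref{t:5} adds, for all $\beta$, is strong well-posedness of \eqref{Airy} and the Markov property.
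\end{itemize}

The main new ingredient is the metric \eqref{metric}. The drift of \eqref{DBM} is monotone in the Euclidean distance, but that distance does not allow particles to be added or removed far away. In the coordinates $s(x_j)$ this costs little. The accumulated force of the distant particles is recorded in the one number $\zeta$. Once $\zeta$ is treated as an independent variable, the remaining pair force satisfies a one-sided Lipschitz bound with the summable weights $k(x_j)$. This gives a Gronwall estimate that is uniform in $N$ and needs no information on gaps or correlation functions.

Section~\ref{s:2} collects preliminaries, and Section~\ref{s:3} proves the stability estimate. Theorems~\ref{t:1} and \ref{t:2} are proved in Section~\ref{s:4}. Sections~\ref{s:5}, \ref{s:6} and \ref{s:7} prove Theorems~\ref{t:3}, \ref{t:4} and \ref{t:5}. Constants $C$ may depend on $\beta$ and may change from line to line.

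\section{Preliminaries}\label{s:2}
\subsection{The state space}
We write $k_j=k(x_j)$. For $z\in\HH$ we write $\eta=\im z$ and $P_z(x)=\eta/|x-z|^2$. Formula \eqref{m} is equivalent to
\begin{equation}\label{m2}
m(z)=a+qz+(1+z^2)\sum_j\frac{k_j}{x_j-z}.
\end{equation}
Since $\im m(z)/\eta=b+\sum_j|x_j-z|^{-2}$, we have at the point $z$
\begin{gather}
|m'|\le\frac{\im m}\eta,\qquad |m''|\le\frac{2\im m}{\eta^2},\qquad \sum_j|x_j-z|^{-4}\le\frac{\im m}{\eta^3},\label{SP}\\
2\sum_jP_z(x_j)^2=\frac{\im m}\eta-\re m'.\label{P2}
\end{gather}
Integration of the first bound gives
\begin{equation}\label{Har}
|m(x+\ii y)|\le\max(y/y',y'/y)\,|m(x+\ii y')| .
\end{equation}
By dominated convergence, $m(\ii y)/y\to\ii b$ and $m'(\ii y)\to b$ as $y\to\infty$. The metric $d$ is finite because $1-|s|\le k$, and it is complete by Fatou's lemma.

\begin{lemma}\label{l:top}
(1) We have $\xi^n\to\xi$ if and only if $\zeta^n\to\zeta$ and $x^n_j\to x_j$ for each $j$. In that case $m^n\to m$ locally uniformly off the poles of $m$, the sequences $((x^n_j-z)^{-2})_j$ converge in $\ell^2$ for $z\in\HH$, and $\limsup b^n\le b$.

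(2) The sets $\{m\in\sM;\,|m(\ii)|\le L\}$ are compact. If $m^n\to m$ and $\xi$ is a labeling of $m$, then the $m^n$ have labelings that converge to $\xi$.
\end{lemma}
\begin{proof}
Assume coordinatewise convergence, and choose $J$ with $x_{-J}<0<x_J$. For large $n$, the ordering gives $k(x^n_j)\le q^n/(|j|-J)$ for $|j|>J$. So the tails of $\sum_jk(x^n_j)^{3/2}$ are uniformly small. Together with \eqref{m2} and Fatou's lemma, this proves (1).

For (2), fix $p\in\R$ and $J\in\Z$, and label so that $x^n_J\le p<x^n_{J+1}$. A diagonal argument, the same tail bound and (1) give a convergent subsequence. If $m^n\to m$, choose $p,J$ with $x_J<p<x_{J+1}$. Then every subsequential limit equals $\xi$.
\end{proof}

\subsection{Finite systems}
We use the following result of C\'epa and L\'epingle.

\begin{lemma}[\cite{CL}]\label{l:CL}
For every $\beta>0$ and every weakly ordered initial point, \eqref{DBM} has a pathwise unique global strong solution. Each $|X^{N,j}-X^{N,l}|^{-1}$, $j\ne l$, is locally integrable in time.
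\end{lemma}

\begin{lemma}\label{l:fin}
If $\xi$ has finitely many particles, then the ISDE has a strong solution on $[0,T_*)$ that satisfies \eqref{I2} for all $z\in\HH$. For $b=0$ it is given by \eqref{DBM} and \eqref{mN}.
\end{lemma}
\begin{proof}
Write $m(z)=\alpha+bz+G(z)$ with $G(z)=\sum_j(x_j-z)^{-1}$. Put $\ell_t(z)=(\alpha+bz)/(1-\gamma bt)$, so that $\partial_t\ell=\gamma\ell\ell'$. Let $\tilde X$ solve \eqref{DBM} with $v_N=0$. Then $X_t=(1-\gamma bt)\tilde X_{t/(1-\gamma bt)}-\gamma\alpha t$ solves
\[
dX^j=dB^j+\gamma\sum_{l\ne j}\frac{dt}{X^j-X^l}-\gamma\ell_t(X^j)\,dt,
\]
and the two driving Brownian motions are adapted functions of each other. This is \eqref{I1} for $m_t=\ell_t+G_t$. We have
\[
-\sum_{j\ne l}\frac1{(x_j-z)^2(x_j-x_l)}=GG'-\frac{G''}2,\qquad \sum_j\frac{\ell(x_j)}{(x_j-z)^2}=(\ell G)' .
\]
Hence It\^o's formula gives \eqref{I2}.
\end{proof}

\subsection{Linear statistics and the phase}
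By \eqref{m2}, the drift in \eqref{I1} is $\gamma$ times
\begin{equation}\label{drift}
-m^{\diamond j}(x_j)=2x_jk_j-a-qx_j+\sum_{l\ne j}\frac{k_l}{k_j(x_j-x_l)} .
\end{equation}
For finite systems, symmetrization therefore gives
\begin{equation}\label{lin}
d\sum_jf(X^j)=\sum_jf'(X^j)\,dB^j+\cG f\,dt,
\end{equation}
where, with $F=f'/k^2$,
\[
\cG f=\sum_j\Big\{\frac12f''(x_j)+\gamma(2x_jk_j-a-qx_j)f'(x_j)\Big\}+\frac\gamma2\sum_{j\ne l}k_jk_l\frac{F(x_j)-F(x_l)}{x_j-x_l}.
\]
The next lemma shows that, when $b=0$, equation \eqref{I1} implies \eqref{I2} up to one real process.

\begin{lemma}\label{l:mod}
Let continuous paths $X^j$ satisfy \eqref{I1}, where $b_t=0$, $q_t$ is locally bounded, and $a_t$ is progressively measurable and locally integrable. Then
\[
\alpha_t=m_t(z)-m_0(z)-\int_0^t\cL m_u(z)\,du+\sum_j\int_0^t\frac{dB^j_u}{(X^j_u-z)^2}
\]
is real and does not depend on $z\in\HH$.
\end{lemma}
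\begin{proof}
By Dini's theorem, $X^j_t\to\pm\infty$ locally uniformly in $t$. So \eqref{lin} holds for $f\in C^2_c$. It extends to $f(x)=(x-z)^{-1}-\re(x-\ii)^{-1}$ by smooth cutoff at scale $R\to\infty$. Indeed $|f^{(n)}|\le Ck^{1+n/2}$ for $n\le2$, so $F'$ is bounded uniformly in $R$ and dominated convergence applies.

For this $f$ we have $\sum_jf(x_j)=m(z)-a$ and $\cG f=\cL m(z)-\re\cL m(\ii)$. The second identity is the computation of Lemma~\ref{l:fin} for finite states with $b=0$, and it follows for all states with $b=0$ by truncation. Thus $\alpha_t$ equals the real part of its own value at $z=\ii$.
\end{proof}

The \emph{phase} $\Phi$ of a state is the harmonic function on $\HH$ with $d\Phi=\im(m\,dz)$ and boundary value $\pi j$ on $(x_j,x_{j+1})$. A shift of labels changes it by a multiple of $\pi$. By Lemma~\ref{l:top}, $\Phi(z)$ is continuous on $\bM$. With $u_j=x_j-x$,
\[
\Phi(x+\ii)-\Phi(x)=\int_0^1\re m(x+\ii y)\,dy=\re m(x+\ii)+\sum_j\{\arctan(1/u_j)-u_jk(u_j)\}.
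\]
Each summand is $O(k(u_j))$, so
\begin{equation}\label{phb}
|\Phi(x+\ii)-\Phi(x)|\le C|m(x+\ii)| .
\end{equation}
For \eqref{DBM} with $v_N=0$, we have $\Phi(z)=\text{const}-\sum_j\vartheta_z(x_j)$, where $\vartheta_z(x)=\int_{-\infty}^xP_z$. It\^o's formula shows that the drift of $\Phi_t(z)$ is $\im\{\frac\gamma2m^2+\frac{1-\gamma}2m'\}$. Hence, along $z_t=\ii\eta_t$ with $\dot\eta_t=-\gamma$,
\begin{equation}\label{phase}
d\,\Phi_t(z_t)=\im\Big\{\frac\gamma2(m_t-\ii)^2+\frac{1-\gamma}2m'_t\Big\}(z_t)\,dt-\sum_jP_{z_t}(X^j_t)\,dB^j_t .
\end{equation}

\section{Stability estimates}\label{s:3}
\subsection{The pair force}
Put $s_j=s(x_j)$ and $c_j=(1-s_j^2)^{1/2}=k_j^{1/2}$. By \eqref{drift} and It\^o's formula, $S^j=s(X^j)$ satisfies
\begin{equation}\label{Seq}
dS^j=c_j^3\,dB^j+g(S^j,\zeta)\,dt+\gamma\sum_{l\ne j}K_{jl}\,dt,
\end{equation}
where
\[
g(s,\zeta)=-\gamma ac^3-\gamma qsc^2+(2\gamma-\tfrac32)sc^4,\qquad K_{jl}=\frac{c_jk_l}{x_j-x_l}=\frac{c_j^2c_l^3}{s_jc_l-s_lc_j}.
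\]
We set $K_{jl}=0$ if $x_j$ or $x_l$ is infinite. Then \eqref{Seq} holds for every $j\in\Z$. Since $x\mapsto\sqrt{1+x^2}$ is $1$-Lipschitz,
\begin{equation}\label{anti}
|K_{jl}+K_{lj}|\le k_jk_l .
\end{equation}
Given two states, put $\delta_j=s_j-s'_j$ and
\[
\bar k_j=\int_0^1\{1-(s'_j+u\delta_j)^2\}\,du\le k_j+k'_j+\delta_j^2 .
\]

\begin{lemma}\label{l:pair}
Let $j\ne l$. Suppose that in neither state do the coordinates $j$ and $l$ coincide at a finite point. Then
\[
\delta_j(K_{jl}-K'_{jl})+\delta_l(K_{lj}-K'_{lj})\le\tfrac52\big(\bar k_l\,\delta_j^2+\bar k_j\,\delta_l^2\big).
\]
\end{lemma}
\begin{proof}
Write $1,2$ for the two indices, and work on the convex set $\{-1<s_2<s_1<1\}$. Put
\[
D=s_1c_2-s_2c_1,\qquad E=s_1c_2+s_2c_1,\qquad H=c_1c_2+s_1s_2 .
\]
With $\partial_n=\partial/\partial s_n$, we have $\partial_1D=H/c_1$ and $\partial_2D=-H/c_2$. Therefore
\begin{align*}
\partial_1K_{12}&=-\frac{2s_1c_2^3}D-\frac{c_1c_2^3H}{D^2},&
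\partial_2K_{12}&=-\frac{3c_1^2c_2s_2}D+\frac{c_1^2c_2^2H}{D^2},\\
\partial_1K_{21}&=\frac{3c_1c_2^2s_1}D+\frac{c_1^2c_2^2H}{D^2},&
\partial_2K_{21}&=\frac{2s_2c_1^3}D-\frac{c_1^3c_2H}{D^2}.
\end{align*}
Let $Q$ be the quadratic form of this Jacobian at $(\delta_1,\delta_2)$. Put $p=c_2\delta_1$ and $r=c_1\delta_2$. Then
\[
Q=-\frac{c_1c_2H}{D^2}(p-r)^2-\frac ED(p^2-r^2)-p^2-r^2+3pr .
\]
Using $c_1c_2H=c_1^2c_2^2+(E^2-D^2)/4$, we complete the square:
\[
Q=-\frac{c_1^2c_2^2}{D^2}(p-r)^2-\Big\{\frac{E(p-r)}{2D}+p+r\Big\}^2+\frac{(p-r)^2}4+5pr\le\frac52(p^2+r^2).
\]
Integration along the segment joining the two points gives the claim for finite coordinates. The functions $K_{12},K_{21}$ extend continuously to $\{-1\le s_2<s_1\le1\}$, and they vanish when $s_1=1$ or $s_2=-1$. The points $(1,1)$ and $(-1,-1)$ are limits of such boundary points. This gives the remaining cases.
\end{proof}

\subsection{Comparison of two solutions}
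To sum Lemma~\ref{l:pair} over infinitely many pairs, we control the force across a cut in the labels.

\begin{lemma}\label{l:flux}
For any two solutions on $[0,T]$,
\[
R_n=\int_0^T\sum_{|j|\le n<|l|}|\delta_j|\,(|K_{jl}|+|K'_{jl}|)\,dt\longrightarrow0\quad\text{in probability.}
\]
\end{lemma}
\begin{proof}
As $j\to\pm\infty$, $S^j\to\pm1$ uniformly on $[0,T]$. Hence $\sum_l\int_0^T|K_{jl}|\,dt<\infty$ for each $j$. For all large $j$ and all $l\le0$, we have $K_{jl}\le Ck_jk_l$ on $[0,T]$. It follows that
\begin{equation}\label{cut0}
\int_0^T\sum_{l\le0<j}K_{jl}\,dt<\infty .
\end{equation}
Now sum \eqref{Seq} over $1\le j\le n$ and integrate over $[0,T]$. The left side is bounded in $n$, because $\sum_{j\ge1}(1-S^j_t)<\infty$. The martingale term is bounded in probability. The terms $g$ are summable, since $|g|\le C(1+|\zeta|)c^2$. The pairs inside $[1,n]$ are controlled by \eqref{anti}, and those with $l\le0$ by \eqref{cut0}. What remains is $\gamma\int\sum_{1\le j\le n<l}K_{jl}\,dt$, and all of its terms have the same sign.

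The same argument applies on the left. So $F_n=\int_0^T\sum_{|j|\le n<|l|}|K_{jl}|\,dt$ is bounded in probability, and so is its analogue $F'_n$. For $n\ge J$,
\[
R_n\le2\int_0^T\sum_{|j|\le J,\,|l|>n}(|K_{jl}|+|K'_{jl}|)\,dt+(F_n+F'_n)\sup_{t\le T,\,|j|>J}|\delta_j| .
\]
Let $n\to\infty$ and then $J\to\infty$.
\end{proof}

\begin{proposition}\label{p:stab}
For each $L>0$ there is $C=C(\beta,L)$ with the following property. Any two solutions on $[0,T]$, with deterministic initial states and the same Brownian motions, satisfy for $0<\ep\le1$
\begin{equation}\label{stab}
\PP\Big(\sup_{t\le T}d(\xi_t,\xi'_t)\ge\ep\Big)\le\PP\Big(\sup_{t\le T}|\zeta_t|\ge L\Big)+e^{CT}\frac{d(\xi_0,\xi'_0)^2}{\ep^2}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\Delta_t=d(\xi_t,\xi'_t)^2$, and let $\sigma$ be the first time that $\Delta_t\ge\ep^2$ or $|\zeta_t|\ge L$. Before $\sigma$ we have $|\zeta'|\le L+1$ and $\sum_j\bar k_j\le2L+2$.

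The functions $c^3$ and $g$ are Lipschitz in $(s,\zeta)$ on the relevant range. By Lemma~\ref{l:pair}, for almost every $t<\sigma$,
\[
\sum_{|j|,|l|\le n,\ j\ne l}\delta_j(K_{jl}-K'_{jl})\le\frac52\sum_l\bar k_l\sum_j\delta_j^2\le C\Delta .
\]

Next consider $\zeta$. We have $(x-\ii)^{-1}=c(s+\ii c)$, so its noise coefficients are $-c_j^2(s_j+\ii c_j)^2$. These are Lipschitz in $s_j$. By \eqref{m2} and \eqref{m}, its drift is
\[
\gamma\zeta\Big\{q+2\ii\sum_j\phi_1(s_j)\Big\}+(1-\gamma)\sum_j\phi_3(s_j),\qquad \phi_n(s)=c^3(s+\ii c)^n .
\]
Since $|\phi_n'|\le Cc$, we have $\sum_j|\phi_n(s_j)-\phi_n(s'_j)|\le C\sum_j\bar k_j^{1/2}|\delta_j|\le C\Delta^{1/2}$. So the drifts of $\zeta$ and $\zeta'$ differ by at most $C\Delta^{1/2}$.

Apply It\^o's formula to $|\zeta-\zeta'|^2+\sum_{|j|\le n}\delta_j^2$, and let $n\to\infty$ using Lemma~\ref{l:flux}. The stopped martingale parts converge in $L^2$. We obtain
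\[
\Delta_{t\wedge\sigma}\le\Delta_0+C\int_0^{t\wedge\sigma}\Delta_u\,du+M_t
\]
with a mean-zero martingale $M$. Gronwall's inequality gives $\E\Delta_{T\wedge\sigma}\le e^{CT}\Delta_0$, which implies \eqref{stab}.
\end{proof}

\begin{lemma}\label{l:apr}
Let $\xi^n$ be finite states converging to $\xi$, and let $T<T_*(\xi)$. Then the solutions of Lemma~\ref{l:fin} satisfy $\lim_{L\to\infty}\limsup_n\PP(\sup_{t\le T}|\zeta^n_t|\ge L)=0$.
\end{lemma}
\begin{proof}
Choose $b'>b$ with $\gamma b'T<1$, and put $L_0=b'/(1-\gamma b'T)$. Let $Z_t=m^n_t(\ii y)/y$. For large $y$, and then large $n$, we have $|Z_0|\le(b+b')/2$. By \eqref{I2} and \eqref{SP}, the drift of $Z$ has modulus at most $\gamma|Z|^2+C|Z|y^{-2}$, and its quadratic variation grows at rate at most $|Z|y^{-4}$.

Outside an event of probability $O(y^{-4})$, we therefore have $|Z_t|\le b'+\gamma\int_0^t|Z_u|^2du$ until $|Z|$ reaches $L_0+1$. This forces $|Z_t|\le L_0$ on $[0,T]$. By \eqref{Har}, $|\zeta^n_t|\le y^2L_0$ on $[0,T]$.
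\end{proof}

\section{Proof of Theorems \ref{t:1} and \ref{t:2}}\label{s:4}
Pathwise uniqueness follows from \eqref{stab}. For existence, fix $T<T_*$. Define $\xi^n$ by moving $x_j$ to $\pm\infty$ for $\pm j>n$ and keeping $\zeta$. Then $\xi^n\to\xi$. By Proposition~\ref{p:stab} and Lemma~\ref{l:apr}, the solutions $\xi^n_t$ are Cauchy in probability in $C([0,T];\bM)$.

Let $\xi_t$ be the limit. It is adapted to the Brownian motions, and its initially infinite coordinates do not move. By Lemma~\ref{l:top}, it satisfies \eqref{I2} for every $z$. Two properties remain to be checked.

\begin{lemma}
No particle of $\xi_t$ reaches $\pm\infty$.
\end{lemma}
\begin{proof}
Fix an integer $L\ge1$. Let $f=\chi k^2$, where $\chi$ is smooth, vanishes on $(-\infty,L]$, and equals $1$ on $[L+1,\infty)$. Then $F=-4xk(x)$ for $x\ge L+1$, so the difference quotient of $F$ belongs to $C_0(\R^2)$. All coefficients in \eqref{lin} are thus continuous on $\bM$, and \eqref{lin} holds for the limit process.

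Put $Z=\sum_jf(X^j)$. Suppose that there is no particle in $(L,L+1)$. The difference quotient has modulus at most $2(k_j+k_l)$ if both particles are to the right of this interval, and at most $C_Lk_j$ if only $x_j$ is. Hence $|\cG f|\le C_L(1+|\zeta|)Z$ and $\sum_jf'(x_j)^2\le CZ^2$. It\^o's formula for $\log Z$ now gives the following, almost surely for all rational $r$ and all $L$: if $Z_r>0$, then $Z$ stays positive up to and including the time at which a particle next enters $(L,L+1)$.

Suppose that some particle first reaches $+\infty$ at time $\tau$. Let $j$ be the least label with $X^j_\tau=+\infty$. Choose $L>X^{j-1}_\tau$ and a rational $r<\tau$ such that $X^{j-1}<L$ and $X^j>L+1$ on $[r,\tau]$. Then $Z_r>0=Z_\tau$, a contradiction. The case $-\infty$ is symmetric.
\end{proof}

\begin{lemma}
The process $\xi_t$ satisfies \eqref{I1}, and each $|X^j-X^l|^{-1}$ is integrable on $[0,T]$.
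\end{lemma}
\begin{proof}
Fix a rational $r\in[0,T)$, a finite interval $J$ of particle labels, and a rational $\ep>0$. Let $\sigma$ be the first time after $r$ at which the block $(X^j)_{j\in J}$ is within distance $\ep$ of another particle, or $|\zeta|+\max_J|X^j|\ge1/\ep$, or $t=T$. For $j\in J$, write the drift of $X^{n,j}$ as
\[
\gamma\sum_{l\in J\setminus\{j\}}\frac1{X^{n,j}-X^{n,l}}+h^{n,j}.
\]
By \eqref{m2} and Lemma~\ref{l:top}, $h^n$ converges uniformly on $[r,\sigma)$, in probability, to the corresponding expression $h$ for $\xi$. The process $h$ is bounded there. Set $h=0$ from time $\sigma$ on.

By Girsanov's theorem and Lemma~\ref{l:CL}, there is a solution $Y$ of the $|J|$-particle equation \eqref{DBM}, with zero constant drift, that starts at time $r$ from $(X^j_r)_{j\in J}$ and is driven by $B+\int h\,dt$. The internal drift is the gradient of a concave function. In the Euclidean norm on $\R^J$ we therefore have, for $r\le t\le\sigma$,
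\[
|X^n_t-Y_t|\le|X^n_r-X_r|+\int_r^t|h^n-h|\,du\longrightarrow0 .
\]
So the block coincides with $Y$, and both claims hold on $[r,\sigma]$ for labels in $J$.

Given $j,l$ and $t$, some block containing $j$ and $l$ is separated from the other particles at time $t$. Hence the relative interiors of these countably many intervals cover $[0,T]$. Compactness completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
We have constructed a strong solution on each $[0,T]$ with $T<T_*$, and these solutions are consistent. Divide \eqref{I2} at $z=\ii y$ by $\ii y$ and let $y\to\infty$. By \eqref{SP} and \eqref{Har}, dominated convergence gives $b_t=b+\gamma\int_0^tb_u^2\,du$. This proves (1).

The convergence in (2) follows from \eqref{stab} and $\limsup b^n\le b$. Pathwise uniqueness and continuous dependence give the Markov property in the usual way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
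The law of $(m_t)$ does not depend on the labeling. By Skorokhod's representation and Lemma~\ref{l:top}(2), the convergence statements reduce to Theorem~\ref{t:1}(2). The same argument applies to any sequence of initial states with $b=0$, finite or not.

Finite states are dense, as we saw above. Their affine part is a limit of functions \eqref{mN}, because $n/(L-z)-n/L\to bz$ when $L\to\infty$ and $n/L^2\to b$. The last assertion is Lemma~\ref{l:top}(2).
\end{proof}

\section{Proof of Theorem \ref{t:3}}\label{s:5}
\begin{lemma}\label{l:bulk}
Let $m\in\sM$ and $w=-v/\gamma+\ii\pi\rho$. Then $m(\ii y)\to w$ as $y\to\infty$ if and only if $\mathbf x\in\sS_\rho$ and
\begin{equation}\label{pv}
m(z)=-\frac v\gamma+\lim_{r\to\infty}\sum_{|x_j|<r}\frac1{x_j-z}.
\end{equation}
In that case $m(y\,\cdot)\to w$ locally uniformly on $\HH$. The cutoff in \eqref{pv} may be replaced by $|x_j-x|<r$ or by $|j|\le n$.
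\end{lemma}
\begin{proof}
If $m(\ii y)\to w$, then $b=0$, and $m(y\,\cdot)\to w$ by Vitali's theorem. So the representing measures $y^{-1}\sum_j\delta_{x_j/y}$ converge vaguely to $\rho\,dx$. This means that $x_j/j\to1/\rho$.

For any state with $b=0$ and $x_j/j\to1/\rho$, convergence of Riemann sums gives
\[
m(\ii y)-a+\sum_{|x_j|<y}x_jk_j\longrightarrow\rho\int_\R\Big(\frac1{u-\ii}-\frac{1_{\{|u|\ge1\}}}u\Big)du=\ii\pi\rho .
\]
Both implications follow. Changing the cutoff alters $o(r)$ terms of size $O(1/r)$.
\end{proof}

Start \eqref{I1}--\eqref{I2} from \eqref{pv}. As long as $|m_t(\ii y)|\le|w|+1$, the drift of $m_t(\ii y)$ is $O(1/y)$ and its quadratic variation rate is $O(y^{-3})$, by \eqref{SP}. Hence, for large $y$,
\[
\PP\Big(\sup_{t\le T}|m_t(\ii y)-m_0(\ii y)|\ge y^{-1/2}\Big)\le Cy^{-2}.
\]
Apply the Borel--Cantelli lemma along the integers, and use \eqref{SP} between them. Almost surely, $m_t(\ii y)\to w$ uniformly in $t\le T$. By Lemma~\ref{l:bulk}, $\sX_t\in\sS_\rho$ and \eqref{pv} holds at all times. So \eqref{I1} is exactly \eqref{Dyson}. The growth bound in \eqref{class} follows from $\sX_t([-r,r])\le2r\im m_t(\ii r)$. This proves existence and the last assertion of the theorem.

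Conversely, let $X$ solve \eqref{Dyson} and satisfy \eqref{class}, and define $m_t$ by \eqref{pv}. The process $a_t$ is locally integrable, by \eqref{drift} and the integrability of one drift. So Lemma~\ref{l:mod} applies. By \eqref{class}, $\im m_t(\ii y)$ is bounded for $t\le T$ and $y\ge1$. Then \eqref{SP} gives, with a random constant,
\[
|\cL m_t(\ii y)|\le C(1+|a_t|+\log y)/y .
\]
Put $z=\ii y$ in Lemma~\ref{l:mod} and let $y\to\infty$. Both integrals tend to zero, and so does $m_t(\ii y)-m_0(\ii y)$. Thus $\alpha=0$. In particular $\zeta_t$ is continuous, so the path is continuous in $\bM$ by Lemma~\ref{l:top}. It solves \eqref{I1}--\eqref{I2}, and Theorem~\ref{t:1} gives uniqueness. \qed

\section{Proof of Theorem \ref{t:4}}\label{s:6}
By Brownian scaling we may take $\pi\rho=1$. We first show that every long-time limit satisfies $m(z)=\ii+O(1/\eta)$. We then show that this bound, holding at all times, determines the law.

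\subsection{A local law for arbitrary initial data}
Let $m\in\sM$ have $b=0$, and let $\tau\ge0$ and $z\in\HH$. The equation $w=m(z+\tau w)$ has a unique solution with $\im w\ge0$; compare \cite{Bi}. Indeed, the self-map $u\mapsto z+\tau m(u)$ of $\HH$ has imaginary part at least $\eta$ and is $o(|u|)$ on the imaginary axis, so its Denjoy--Wolff point lies in $\HH$. By Hurwitz's theorem, the solution is continuous in $m$.

\begin{lemma}\label{l:loc}
Let $m_0$ have $b=0$. Let $T>0$ and $\eta=\im z\ge1$, and let $w=m_0(z+\gamma Tw)$. If $|w-\ii|<1/4$, then
\[
\PP\big(|m_T(z)-w|>\lambda/\eta\big)\le Ce^{-\lambda^2/C}\qquad(0<\lambda\le\eta/4),
\]
where $C$ depends only on $\beta$.
\end{lemma}
\begin{proof}
By Theorem~\ref{t:2}, it suffices to treat \eqref{DBM}. Put $\tau=\gamma(T-t)$, and define $w_t$ and $u_t$ by
\[
w_t=m_t(u_t),\qquad u_t=z+\tau w_t .
\]
Then $w_0=w$ and $w_T=m_T(z)$. Put $y=\im u_t$, $V=\sum_j|X^j-u_t|^{-4}$ and $J=1-\tau m_t'(u_t)$. By \eqref{P2},
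\begin{equation}\label{ReJ}
\re J=\eta/y+2\tau y^2V>0 .
\end{equation}
So $w_t$ is a smooth function of time and the particle positions. In It\^o's formula the term $\gamma mm'$ cancels against the derivative of $\tau$. What remains is
\[
J\,dw_t=-\sum_j\frac{dB^j}{(X^j-u_t)^2}+\Big\{\frac{1-\gamma}2m''+\frac{\tau^2m''}{2J^2}\sum_j\frac1{(X^j-u_t)^4}+\frac{2\tau}J\sum_j\frac1{(X^j-u_t)^5}\Big\}dt .
\]

Stop when $|w_t-w|=\lambda/\eta$. Until then $1/2\le\im w_t\le3/2$, so $y$ is comparable to $\eta+\tau$. The quadratic variation rate of $w_t$ is $R=V/|J|^2$. From \eqref{ReJ} we get $|J|^2\ge8\eta\tau yV$ and $|J|\ge\eta/y$. Use the first bound for $\tau\ge\eta$, and the second with \eqref{SP} for $\tau\le\eta$. This gives
\[
R\le C\eta^{-1}(\eta+\tau)^{-2}.
\]
By the Cauchy--Schwarz inequality, $|m''|\le2(V\im w_t/y)^{1/2}$. So the drift of $w_t$ has modulus at most
\[
C(R/y)^{1/2}(1+\tau^2R)+2\tau R/y\le C\eta^{-1/2}(\eta+\tau)^{-3/2}.
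\]
The total drift is thus at most $C/\eta$, and the total quadratic variation is at most $C/\eta^2$. The exponential martingale inequality completes the proof.
\end{proof}

\subsection{A contraction estimate}
Let $X$ and $Y$ solve \eqref{DBM} with $v_N=0$, the same labels, the same Brownian motions and deterministic initial points. Put $\eta_t=1+\gamma(T-t)$ and $z_t=\ii\eta_t$. Write $P=P_{z_t}$ and $\vartheta=\vartheta_{z_t}$, and evaluate all functions $m$ and $\Phi$ at $z_t$. Define
\begin{gather*}
W_t=\sum_j|\vartheta(X^j_t)-\vartheta(Y^j_t)|,\qquad \Theta_t=\sum_j\{\vartheta(X^j_t)-\vartheta(Y^j_t)\}=\Phi^Y_t-\Phi^X_t,\\
\epsilon_t=\eta_t^{-2}+\sum_{m\in\{m^X_t,\,m^Y_t\}}\big(|m-\ii|/\eta_t+|m'|\big),\qquad \Lambda=\int_0^T\eta_t^{1/2}\epsilon_t\,dt .
\end{gather*}

\begin{lemma}\label{l:con}
There is $C=C(\beta)$ such that
\[
\E\big[e^{-C\Lambda}W_T^2\big]\le\eta_0^{-1/4}\big(W_0^2+\eta_0^{1/2}\Theta_0^2\big).
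\]
\end{lemma}
\begin{proof}
Writing $m^Y-m^X=\sum_j\int_{Y^j}^{X^j}(x-z)^{-2}dx$, we find
\begin{equation}\label{Wb}
|m^X-m^Y|\le\frac W\eta,\qquad|(m^X-m^Y)'|\le\frac{2W}{\eta^2},\qquad\sum_j|P(X^j)-P(Y^j)|\le\frac W\eta .
\end{equation}
By \eqref{phase}, the drift of $\Theta$ has modulus at most $C\epsilon W$, and its quadratic variation rate is at most $\epsilon W^2$.

Put $U^j=X^j\vee Y^j$ and $L^j=X^j\wedge Y^j$. Then $W=\Phi^L-\Phi^U$ and $m^U+m^L=m^X+m^Y$, and \eqref{Wb} holds also for $(U,L)$. Since $X^j-Y^j$ is absolutely continuous, no local time appears in $U^j$:
\[
dU^j=dB^j+\gamma\Big\{\sum_{l\ne j}\frac1{U^j-U^l}-r_j\Big\}dt .
\]
Here, when $X^j\ge Y^j$,
\[
r_j=\sum_{l:\,X^l<Y^l}\int_{X^l}^{Y^l}\frac{dx}{(U^j-x)^2},
\]
and otherwise the roles of $X$ and $Y$ are exchanged. The triangle with vertices $x,x',z$ has area $\eta|x-x'|/2$. So $\eta|x-x'|\le|x-z||x'-z|$, that is, $(x-x')^{-2}\ge P(x)P(x')$. Consequently
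\[
r_j\ge\tfrac12P(U^j)(W-|\Theta|).
\]
In the same way, the drift of $L^j$ exceeds the drift in \eqref{DBM} by at least $\frac\gamma2P(L^j)(W-|\Theta|)$.

Repeat the computation of \eqref{phase} for $U$ and $L$, keeping these extra terms. The quadratic variation rate of $W$ is at most $\epsilon W^2$. By \eqref{P2}, its drift is at most
\[
C\epsilon W-\frac\gamma2(W-|\Theta|)\sum_j\{P(X^j)^2+P(Y^j)^2\}\le C\epsilon W-\frac\gamma{2\eta}(W-|\Theta|).
\]

Since $|\Theta|\le W$ and $\dot\eta=-\gamma$, the drifts of $W^2$ and of $\eta^{1/2}\Theta^2$ are respectively at most
\[
C\epsilon W^2-\frac\gamma{4\eta}(W^2-\Theta^2),\qquad C\epsilon\eta^{1/2}W^2-\frac\gamma{2\eta}\,\eta^{1/2}\Theta^2 .
\]
As $\eta\ge1$, the drift of $\mathcal V=W^2+\eta^{1/2}\Theta^2$ is at most $(C\epsilon\eta^{1/2}-\frac\gamma{4\eta})\mathcal V$. Hence $\eta_t^{-1/4}\exp(-C\int_0^t\eta^{1/2}\epsilon)\,\mathcal V_t$ is a nonnegative supermartingale.
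\end{proof}

\subsection{Identification of the limit}
We call a family $(\nu_t)_{t\in\R}$ of laws on $\sM$ \emph{flat} if, for some $C$,
\begin{equation}\label{flat}
\int|m(z)-\ii|^2\,d\nu_t\le C\eta^{-2}\qquad(t\in\R,\ \eta=\im z\ge1),
\end{equation}
and if the solution with initial law $\nu_t$ has law $\nu_{t+u}$ at each time $u\ge0$.

We record three consequences of \eqref{flat}. First, Cauchy's formula and \eqref{SP} give
\begin{equation}\label{flat2}
\int|m'(z)|\,d\nu_t\le C\eta^{-2}\qquad(\eta\ge1).
\end{equation}
Second, summing \eqref{flat} over $z=\ii,2\ii,\dots$ shows that $m(\ii y)\to\ii$ almost surely. So $\nu_t$ is carried by the functions \eqref{pv} with $v=0$ and $\mathbf x\in\sS_\rho$. Third, by Lemma~\ref{l:bulk} and Theorem~\ref{t:1}, the solution from such a state is the limit of the systems \eqref{DBM} with $v_N=0$ started from $(x_j)_{|j|\le n}$. In particular it satisfies \eqref{phase}.

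\begin{proposition}\label{p:flat}
There is at most one flat family.
\end{proposition}
\begin{proof}
Let $\nu$ and $\nu'$ be flat. It suffices to prove $\nu_0=\nu'_0$.

\emph{Equidistribution of the phase.} For an integer $n\ne0$ and $\eta\ge1$, put
\[
\varphi_n(\eta)=\int e^{2\ii n\Phi(\ii\eta)}\,d\nu_{(1-\eta)/\gamma}.
\]
This does not depend on the labeling. By \eqref{flat}, \eqref{flat2} and \eqref{P2}, the drift in \eqref{phase} is $O(\eta^{-2})$ in $L^1$, and the quadratic variation rate is $1/(2\eta)+O(\eta^{-2})$ in $L^1$. With $p=n^2/\gamma$, It\^o's formula gives
\[
\frac{d\varphi_n}{d\eta}=\frac p\eta\,\varphi_n+O(p\,\eta^{-2}).
\]
Integrate the derivative of $\eta^{-p}\varphi_n$ from $\eta$ to $\infty$. We get $|\varphi_n(\eta)|\le C/\eta$, uniformly in $n\neq0$. The same bound holds for $\nu'$.

\emph{The coupling.} Fix $T>0$ and put $\eta_0=1+\gamma T$. Consider the laws of $\Phi(\ii\eta_0)$ modulo $\pi$ under $\nu_{-T}$ and $\nu'_{-T}$. By Parseval's identity, their integrals against a $1$-Lipschitz function on $\R/\pi\Z$ differ by at most $C(\sum_{n\ne0}n^{-2}\eta_0^{-2})^{1/2}$. By Kantorovich duality, we can therefore couple and label two states $X_0,Y_0$ with laws $\nu_{-T},\nu'_{-T}$ so that
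\[
\E|\Theta_0|\le C/\eta_0,\qquad\Theta_0=\Phi^Y_0(\ii\eta_0)-\Phi^X_0(\ii\eta_0).
\]
For $x\in\R$, integrate $m-\ii$ from $\ii\eta_0$ up to height $\eta_0+|x|$, then horizontally, and then down to $x+\ii$. By \eqref{flat} and \eqref{phb}, each of the two states satisfies
\[
\E|\Phi(x)-x-\Phi(\ii\eta_0)|\le C\log(1+\eta_0+|x|).
\]
Since $W_0=\pi^{-1}\int|\Phi^X_0(x)-\Phi^Y_0(x)|P_{\ii\eta_0}(x)\,dx$, we obtain $\E W_0\le C\log(1+\eta_0)$.

\emph{Contraction.} Run both states with the same Brownian motions. Apply Lemma~\ref{l:con} to the truncations $|j|\le n$, conditionally on the initial states. For fixed $z\in\HH$ we have $|m^X_T(z)-m^Y_T(z)|\le C_zW_T$, as in \eqref{Wb}. Letting $n\to\infty$ and using Fatou's lemma, we get for the infinite systems
\[
\E\big[e^{-C\Lambda}|m^X_T(z)-m^Y_T(z)|^2\,\big|\,X_0,Y_0\big]\le C_z\big(\eta_0^{-1/4}W_0^2+\eta_0^{1/4}\Theta_0^2\big).
\]
The right side tends to zero in probability as $T\to\infty$. By \eqref{flat} and \eqref{flat2}, $\E\Lambda\le C\int_1^\infty\eta^{-3/2}d\eta$ for all $T$. So $m^X_T(z)-m^Y_T(z)\to0$ in probability for each $z$. The laws of $m^X_T$ and $m^Y_T$ are $\nu_0$ and $\nu'_0$, whence $\nu_0=\nu'_0$.
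\end{proof}

\begin{proposition}\label{p:conv}
There is a flat family, and it is constant in time; denote its value by $\nu$. Let $m^n_0$ be random initial states with $b=0$, and let $T_n\to\infty$. If $m^n_0(T_n\,\cdot)\to\ii$ locally uniformly in probability, then the law of $m^n_{T_n}$ converges to $\nu$.
\end{proposition}
\begin{proof}
Fix $t\in\R$ and $z$ with $\eta\ge1$. By Hurwitz's theorem, the solution of $w=m^n_0(z+\gamma(T_n+t)w)$ tends to $\ii$ in probability. By Lemma~\ref{l:loc} with large $\eta$, together with \eqref{Har} and Lemma~\ref{l:top}, the laws of $m^n_{T_n+t}$ are tight. Every limit law $\nu_t$ satisfies
\[
\nu_t\big(|m(z)-\ii|>\lambda/\eta\big)\le Ce^{-\lambda^2/C}\qquad(\lambda\le\eta/4).
\]
Applying this at height $2^l\eta$ and using \eqref{Har}, we also get $\nu_t(|m(z)|>2^{l+1})\le Ce^{-4^l\eta^2/C}$ for $l\ge0$. These two bounds give \eqref{flat}. In particular $b=0$ under $\nu_t$.

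Any subsequence has a further subsequence along which the laws converge for all negative integers $t$. By the Markov property and Theorem~\ref{t:1}(2), they then converge for all real $t$, and the limits form a flat family. Such sequences $m^n_0$ exist by Lemma~\ref{l:bulk}, so a flat family exists. A time shift of a flat family is flat. Proposition~\ref{p:flat} now gives all the assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:4}]
We first identify $\nu$. Start \eqref{DBM} with $v_N=0$ from the origin. For fixed $\ep\in(0,1)$, the semicircle law gives, in probability,
\[
m^N_{(1-\ep)N/\gamma}(Nz)\longrightarrow\frac{-z+\sqrt{z^2-4(1-\ep)}}{2(1-\ep)}.
\]
The right side tends to $\ii$ as $z\to0$ and $\ep\to0$. So if $\ep_N\to0$ slowly enough, Proposition~\ref{p:conv} applies to the states at time $(1-\ep_N)N/\gamma$, with $T_N=\ep_NN/\gamma$. Thus the law of $m^N_{N/\gamma}$ converges to $\nu$. Its poles have the law \eqref{GbE} with $t=N/\gamma$, which converges to Sine$_\beta$ with density $1/\pi$ by \cite{VV}. Hence this is the law of the poles under $\nu$.

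Now let $\mathbf x\in\sS_\rho$, let $m_0$ be given by \eqref{pv} with $v=0$, and let $T_n\to\infty$. The solution of \eqref{Dyson} with drift $v$, at time $T_n$, equals the solution with zero drift started from $m^n_0(z)=m_0(z-vT_n)$. By Lemma~\ref{l:bulk}, $m^n_0(T_nz)=m_0(T_n(z-v))\to\ii$. So $\sX_{T_n}$ converges to Sine$_\beta$ by Proposition~\ref{p:conv}.

The law Sine$_\beta$ is carried by $\sS_\rho$ and is invariant for $v=0$, because $\nu$ is a constant flat family. It is translation invariant, so it is invariant for every $v$. Convergence from every point of $\sS_\rho$ excludes any other invariant probability measure there.
\end{proof}

\section{Proof of Theorem \ref{t:5}}\label{s:7}
We use two static results for \eqref{GbE}. Put $R=2\sqrt{\gamma Nt}$. By \cite{RRV}, any fixed number of largest points, centered at $R$ and multiplied by $2N^{2/3}/R$, converge jointly to the largest points of Airy$_\beta$. By the optimal local law of \cite{BMP}, there is $c>0$ such that, for every $p\ge1$,
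\begin{equation}\label{BMP}
\Big\|\sum_j\frac1{x_j-z}-\frac{-z+\sqrt{z^2-R^2}}{2\gamma t}\Big\|_{L^p}\le\frac{C_p}\eta\qquad(0<\eta\le cR,\ |\re z|\le R+\eta).
\end{equation}
For a configuration $\mathbf x$, put
\[
m_{\rm Ai}[\mathbf x](z)=\lim_{r\to\infty}\Big\{\sum_{|x_j|<r}\frac1{x_j-z}+\frac{2\sqrt r}\pi\Big\}.
\]

\begin{lemma}\label{l:Ai}
Let $\mathbf x$ have law Airy$_\beta$. Then $m_{\rm Ai}[\mathbf x]$ exists almost surely, it belongs to $\sM$ with $b=0$, and
\begin{equation}\label{Ailaw}
\|m_{\rm Ai}[\mathbf x](z)-\sqrt z\|_{L^p}\le C_p/\eta\qquad(\re z<\eta).
\end{equation}
For each $t\ge0$, the function $\sum_j(A^{N,j}_t-z)^{-1}+N^{1/3}-\gamma t/2$ converges in law to $m_{\rm Ai}[\mathbf x]$, jointly with the labeled particles.
\end{lemma}
\begin{proof}
Take the parameter $N^{1/3}/\gamma+t$ in \eqref{BMP}. Then $R=2N^{2/3}+\gamma N^{1/3}t-\gamma^2t^2/4+o(1)$, and the deterministic term at $R+z$ is $-N^{1/3}+\gamma t/2+\sqrt z+o(1)$. So the functions in the statement are tight. Any limit $m$ has Airy$_\beta$ poles and satisfies the bound in \eqref{Ailaw}.

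Let $n(r)$ be the number of poles larger than $-r$, so that $\Phi(-r)=-\pi n(r)$. Integrate $m-\sqrt z$ along the polygon $\ii,\ \ii r,\ -r+\ii r,\ -r+\ii$, and use \eqref{phb}. For $r\ge1$ this gives
\[
\|\Phi(-r)-\Phi(\ii)+\tfrac23r^{3/2}\|_{L^p}\le C_p\sqrt r .
\]
By the Borel--Cantelli lemma and monotonicity, $n(r)=\frac2{3\pi}r^{3/2}+O(r^{2/3})$ almost surely. We also have
\[
\int_{-r}^0\frac{\sqrt{-x}\,dx}{\pi(x-z)}+\frac{2\sqrt r}\pi\longrightarrow\sqrt z .
\]
Integration by parts now shows that $m_{\rm Ai}[\mathbf x]$ exists and equals $\sqrt{\ii y}+O(y^{-1/3})$ at $z=\ii y$. The difference $m-m_{\rm Ai}[\mathbf x]$ is affine and tends to zero in probability along the imaginary axis. Hence it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:5}]
The processes $A^{N,j}_t-\gamma^2t^2/4$ solve \eqref{DBM} with $v_N=-\gamma N^{1/3}$. By Lemma~\ref{l:Ai} and Theorem~\ref{t:2}, they converge to the solution $(X,m)$ of \eqref{I1}--\eqref{I2} with $m_0=m_{\rm Ai}[X_0]$. Thus $A^j_t=X^j_t+\gamma^2t^2/4$. Put
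\begin{equation}\label{acc}
\tilde m_t(z)=m_t(z-\gamma^2t^2/4)-\gamma t/2 .
\end{equation}
By Lemma~\ref{l:Ai} at time $t$, the configuration $A_t$ has law Airy$_\beta$ and $\tilde m_t=m_{\rm Ai}[A_t]$ almost surely. The change of variables \eqref{acc} turns \eqref{I1}--\eqref{I2} into the time-homogeneous system
\begin{equation}\label{I3}
dA^j=dB^j-\gamma\tilde m^{\diamond j}(A^j)\,dt,\qquad d\tilde m(z)=\Big\{\cL\tilde m(z)-\frac\gamma2\Big\}dt-\sum_j\frac{dB^j}{(A^j-z)^2}.
\end{equation}
The first equation is \eqref{Airy}, so $A$ is a strong solution. By Theorem~\ref{t:1}, $(A,\tilde m)$ is a time-homogeneous Markov process. At each time it is almost surely a fixed function of $A_t$, and its one-time law is constant. Hence $A$ is a stationary Markov process.

For uniqueness, let $A$ be any solution in the stated class. Put $\tilde m_t=m_{\rm Ai}[A_t]$, taking $a_t=0$ when the limit does not exist. By \eqref{Ailaw}, $a_t$ is locally integrable, so Lemma~\ref{l:mod} applies. Take $z=\ii y$ there and let $y\to\infty$. By \eqref{Ailaw} and Cauchy's formula, $\cL\tilde m_u(\ii y)\to\gamma/2$ in $L^1$, uniformly in $u$. The martingale term and $\tilde m_t(\ii y)-\tilde m_0(\ii y)$ tend to zero in $L^2$. So $\alpha_t=-\gamma t/2$ almost surely for each $t$.

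Thus a continuous modification of $\tilde m$ solves \eqref{I3}. Inverting \eqref{acc} gives a solution of \eqref{I1}--\eqref{I2} that starts from $m_{\rm Ai}[A_0]$. It is unique by Theorem~\ref{t:1}.
\end{proof}

\end{document}
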